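\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\R{{\mathbb R}}
\def\M{{\mathcal M}}
\def\Sing{{\mathcal S}}
\def\I{{\mathcal I}}
\def\id{{\rm id}}
\def\sd{{\rm sd}}
\def\dist{{\rm dist}}
\def\dH{{\rm dist}_{\rm H}}

\title{Stability of mean curvature flow under surgery and\\
optimal-order convergence of parametric FEM through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A parametric finite element method for mean curvature flow is shown to keep its optimal order after singularities and changes of topology, without any mesh refinement near the singularities. The main tool is a new stability theorem: if all singularities are spherical or cylindrical, degenerate or not, then arbitrary surgeries at length scale $R$ change the regular part of the flow by $O(R^N)$ for every $N$. This is combined with a surgery that can be performed on any hypersurface, and with a negative-norm error estimate, to obtain a spatially semidiscrete algorithm on quasi-uniform meshes that never breaks down. For surfaces in $\R^3$, its Hausdorff error at regular times is $O(h^{k+1})$ for elements of degree $k\ge2$ and $O(h^{2-\epsilon})$ for linear elements, and a post-processed surface converges with order $2k-\epsilon$. This covers generic surfaces, all mean convex surfaces and all embedded spheres. The results extend to $d$-dimensional hypersurfaces when $2k\ge d$. With no assumption on the singularities, the order $k/(k+1)-\epsilon$ is proved in terms of the level set function.
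\end{abstract}

\section{Introduction}

A family of closed hypersurfaces $\Gamma(t)\subset\R^{d+1}$ moves by mean curvature if its velocity is $v=-Hn$, where $n$ is the outer unit normal and $H$ is the mean curvature. Parametric finite element methods (FEMs), which go back to Dziuk \cite{Dziuk}, compute this motion by moving the nodes of a triangulated surface. They need unknowns only on the surface, and they can have high order.

The first convergence proof for general closed surfaces is due to Kov\'acs, Li \& Lubich \cite{KLL}, who discretized the following system for the flow map $X$ and the pair $u=(n,H)$:
\begin{equation}\label{system}
\partial_tX=-(Hn)\circ X,\qquad
\partial_t^\bullet u-\Delta_{\Gamma(t)}u=|\nabla_{\Gamma(t)}n|^2u .
\end{equation}
They obtained order $k$ in $H^1$ for elements of degree $k\ge2$. By means of a dynamic Ritz projection, Li \& Tang \cite{LT} proved the optimal order $k+1$ in $L^2$ for all $k\ge1$. Convergence is also known for high-order versions of the methods of Dziuk \cite{BaiLi} and of Barrett, Garcke \& N\"urnberg \cite{BGN,YLi}, and for other methods with tangential motion \cite{DS,HLT}. All these results concern an interval on which the flow is smooth. However, every closed surface becomes singular in finite time, and a neck may pinch off when most of the evolution still lies ahead.

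Past singularities, the solution is defined by the level set flow \cite{CGG,ES}. Rates of low order are known in this regime for level set and phase field methods \cite{Deck,NV}. Kov\'acs \cite{Kovacs} combined the method of \cite{KLL} with a numerical surgery, and left the convergence of the resulting algorithm open. In the continuous setting, flows with surgery were constructed in \cite{HS,BH,HK,DH,Sz}, and their convergence to the level set flow was first proved by Lauer \cite{Lauer} and Head \cite{Head}. Lauer's argument, made quantitative by Haslhofer \cite{Has}, bounds the error by a multiple of the surgery scale. Since a mesh of size $h$ cannot resolve a surgery at a scale below $h$, such a bound gives at best $O(h)$, whatever the polynomial degree. This leads to two questions:
\begin{itemize}
\item How much does a surgery actually change the later flow?
\item Can a parametric FEM pass through singularities which it does not resolve, and still converge with the order that it has for smooth flows?
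\end{itemize}

We answer both questions for flows whose singularities are spherical or cylindrical. The effect of surgery on the regular part of the flow is smaller than every power of the surgery scale. Therefore surgeries may be done at a scale much \emph{larger} than $h$, where the FEM is still very accurate, and the optimal order is retained. No nondegeneracy is assumed: type II neckpinches, curves of singular points and all cylinders $S^j\times\R^{d-j}$ are allowed.

Several ideas in the proofs come from earlier work. Lauer \cite{Lauer} observed that surgeries preserve balls above the surgery scale. Hershkovits \& White \cite{HW} used local arrival time functions in comparison arguments near mean convex singularities. Weighting a perturbation by a high power of the curvature scale, and closing the estimate by blow-up, is modeled on the work of Bamler \& Kleiner on Ricci flow \cite{BK1}. Our surgery is a smooth relative of Ilmanen's interposition lemma \cite{Ilm} and uses Donaldson's method for uniform transversality \cite{Don}. The post-processing follows the principle of Bramble \& Schatz \cite{BS}.

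\section{Flows with surgery and main results}

Let $\Omega^0\subset\R^{d+1}$, $d\ge2$, be a bounded open set with smooth boundary $\Gamma^0$. We write $\sd_D$ for the signed distance to $\partial D$, positive in $D$, with $\sd_\emptyset=-\infty$, and $\dH$ for the Hausdorff distance. Let $w$ be the viscosity solution \cite{CGG,ES} of
\[
\partial_tw=G[w],\qquad w(\cdot,0)=\max(\sd_{\Omega^0},-1),\qquad\mbox{where}\quad
G[f]:=\Delta f-\frac{\nabla^2f(\nabla f,\nabla f)}{|\nabla f|^2}.
\]
It is $1$-Lipschitz in space. The level set flow is given by $\Omega(t)=\{w(\cdot,t)>0\}$ and $\Gamma(t)=\{w(\cdot,t)=0\}$. We fix $T$ larger than its extinction time and let $\M=\{w=0\}\subset\R^{d+1}\times[0,T]$. A point of $\M$ is \emph{regular} if near this point $\M$ is a smooth mean curvature flow which separates $\{w>0\}$ from $\{w<0\}$. The other points of $\M$ form the singular set $\Sing$. A time is regular if $\Sing$ has no point at that time. The curvature scale is
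\[
\rho=(1+H^2)^{-1/2}\ \mbox{ on }\M\setminus\Sing,\qquad \rho=0\ \mbox{ on }\Sing .
\]
We say that the flow has \emph{cylindrical singularities} if the following hold.
\begin{enumerate}
\item[(A1)] At each singular point, some tangent flow is a round shrinking $S^j\times\R^{d-j}$, $1\le j\le d$, of multiplicity one. The $d$-dimensional Hausdorff measure of $\Sing$ is zero.
\item[(A2)] Near each singular point, $\M$ is the graph $\{t=\phi(x)\}$ of a continuous function, and it separates $\{w>0\}$ from $\{w<0\}$.
\item[(A3)] If regular points $P_i$ tend to a singular point, then $|H(P_i)|\to\infty$. After parabolic dilation about $P_i$ by $|H(P_i)|$, a subsequence of the flows converges smoothly on compact subsets of $\R^{d+1}\times(-\infty,0]$ to a flow of complete connected convex hypersurfaces with positive and bounded mean curvature.
\end{enumerate}
All of this is known to follow from the condition on tangent flows. The size of $\Sing$ is estimated in \cite{CM}, and the flow does not fatten by \cite{HW}. Properties (A2) and (A3) are the mean convex and canonical neighborhood theorems, proved in \cite{CHH} for $d=2$, in \cite{CHHW} for $j\ge d-1$, and in \cite{BL} in general. The limits in (A3) are products of a Euclidean factor with a translator or a compact convex flow, so their curvature is bounded for $t\le0$. The condition on tangent flows holds for every mean convex $\Gamma^0$ \cite{White1,White2}. In $\R^3$ it also holds for every embedded sphere, and for an open and dense set of closed embedded surfaces \cite{CCMS,BK2}.

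We use a very weak notion of surgery. Let $R>0$ and $\nu\ge0$. An \emph{$(R,\nu)$-flow} consists of a finite partition $0=t_0<t_1<\cdots$ of $[0,T]$ and bounded open sets $D_j(t)$, $t\in[t_j,t_{j+1}]$, possibly empty, with $D_0(0)=\Omega^0$. Their boundaries $\Sigma_j(t)$ are smooth embedded mean curvature flows. For $j\ge1$, the sets $D^-=D_{j-1}(t_j)$ and $D^+=D_j(t_j)$ satisfy
\begin{equation}\label{ball}
\pm\,\sd_{D^-}(x)\ge R+\nu(t_j-t_{j-1})\quad\Longrightarrow\quad\pm\,\sd_{D^+}(x)\ge R
\end{equation}
for all $x$ and both signs. Thus balls of radius $R$ stay on their side of the surface, up to an error $\nu$ per unit time, and anything thinner may be changed at will. A larger ball is a union of smaller ones, so an $(R,\nu)$-flow is also an $(R',\nu')$-flow for $R'\ge R$ and $\nu'\ge\nu$.

Our first main result is a stability theorem for such flows.

\begin{theorem}\label{THM1}
{\rm(a)} If $R+\nu T<1$, every $(R,\nu)$-flow satisfies $|w(\cdot,t)|\le R+\nu T$ on $\Sigma_j(t)$.

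{\rm(b)} Assume that the level set flow has cylindrical singularities, and let $E>0$. There exist $C,\sigma_0>0$, depending only on $\Omega^0$, $T$ and $E$, such that every $(R,\nu)$-flow with $\sigma:=R+\nu^{1/(E+2)}\le\sigma_0$ has the following property. If $x$ lies in $\Sigma_j(t)$ or in the symmetric difference $D_j(t)\triangle\Omega(t)$, then there is a point $Q\in\M$ with
\begin{equation}\label{weighted}
|(x,t)-Q|\le C\sigma^2\Big(\frac{\sigma}{\sigma+\rho(Q)}\Big)^{E}.
\end{equation}
In particular, for every compact set $\I$ of regular times, every $N$ and all sufficiently small $R,\nu$,
\begin{equation}\label{regular}
\dH(\Sigma_j(t),\Gamma(t))\le C_{N,\I}\,(R^N+\nu)\qquad\mbox{for }t\in\I\cap[t_j,t_{j+1}],
\end{equation}
and $D_j(t)\triangle\Omega(t)$ lies within the same distance of $\Gamma(t)$.
\end{theorem}

\begin{remark}
The constants do not depend on the number of surgeries. The factor $\sigma^2$ is sharp, because a sphere discarded at radius $R/2$ vanishes too early by the time $R^2/(8d)$. The surgeries of \cite{HS,BH,HK} only remove thin pieces, so they define $(R,0)$-flows with $1/R$ proportional to the lowest curvature threshold; see \cite{Lauer,Has}. By \eqref{regular}, these flows converge at regular times faster than any power of $R$.
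\end{remark}

We now describe the algorithm. Fix a degree $k$ with $2k\ge d$, which is no restriction for surfaces in $\R^3$, and put $m=3k+d+8$. A bounded open set $D$ is \emph{$r$-regular} if $\sd_D$ is smooth on $\{|\sd_D|<r\}$ and satisfies there
\begin{equation}\label{rreg}
|\nabla^l\sd_D|\le r^{1-l}\qquad\mbox{for }2\le l\le m .
\end{equation}
For small $h/r$, the boundary $\Sigma$ of such a set can be triangulated by flat simplices of size $h$ with vertices on $\Sigma$, so that the closest point projection onto $\Sigma$ is a homeomorphism and the mesh is shape-regular and quasi-uniform with constants depending only on $d$ \cite{BO,BG}. Let $V_h$ be the space of Lagrange elements of degree $k$, lifted to $\Sigma$ by this projection \cite{Demlow}. A function $X_h(\cdot,t)\in V_h^{d+1}$ defines the surface $\Gamma_h(t)=X_h(\Sigma,t)$ and identifies $V_h$ with the finite element space on $\Gamma_h(t)$. The semidiscrete FEM for \eqref{system} determines $X_h$ and $u_h=(n_h,H_h)\in V_h^{d+2}$ by
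\begin{equation}\label{FEM}
\begin{aligned}
\partial_tX_h&=-\Pi_h(H_hn_h),\\
\int_{\Gamma_h(t)}\big(\partial_t^\bullet u_h\cdot\chi+\nabla_{\Gamma_h}u_h:\nabla_{\Gamma_h}\chi\big)
&=\int_{\Gamma_h(t)}|\nabla_{\Gamma_h}n_h|^2\,u_h\cdot\chi\qquad\forall\,\chi\in V_h^{d+2},
\end{aligned}
\end{equation}
with initial values $\Pi_h^0\id$ and $\Pi_h^0u$ on $\Sigma$. We treat two variants and assign an exponent $p$ to each.
\begin{enumerate}
\item[(I)] $\Pi_h$ and $\Pi_h^0$ are the Lagrange interpolation $I_h$, and $p=k+1$. This is the scheme of \cite{LT}.
\item[(P)] $\Pi_h$ and $\Pi_h^0$ are the orthogonal projections in $L^2(\Gamma_h(t))$ and $L^2(\Sigma)$, and $p=2k$.
\end{enumerate}
The algorithm has a second length parameter $r\gg h$. It starts from $D_0=\Omega^0$ and uses restart times with $\tau_0r^2/2\le t_{j+1}-t_j\le\tau_0r^2$, where $\tau_0$ is a constant. For small $r$, any prescribed output time can be taken as one of the $t_j$. Given an $r$-regular set $D_j$ with boundary $\Sigma_j$, it proceeds as follows.
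\begin{enumerate}
\item \emph{Evolution.} Triangulate $\Sigma_j$ and solve \eqref{FEM} on $[t_j,t_{j+1}]$, starting from $\Gamma_h^j:=(\Pi_h^0\id)(\Sigma_j)$.
\item \emph{Reconstruction.} Replace $\Gamma_h(t_{j+1})$ by the smooth surface defined by the local averages \eqref{filter}--\eqref{blend}.
\item \emph{Surgery.} Define $D_{j+1}$ from the reconstructed surface by formula \eqref{surgery}.
\end{enumerate}
No information about the exact flow or its singularities is used. Our second main result says that the algorithm is always well defined and fits into the framework of Theorem \ref{THM1}.

\begin{theorem}\label{THM2}
For every $\delta\in(0,1)$ there exist $\tau_0,\Lambda,c_0>0$, depending only on $d$, $k$ and $\delta$, such that the following holds if $\Omega^0$ is $r$-regular and $h\le c_0r$. The algorithm can be carried out for all $j$, and all $D_j$ are $r$-regular. The exact mean curvature flows $D_j(t)$ with $D_j(t_j)=D_j$ form an $(R,\nu)$-flow with
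\[
R=\Lambda r,\qquad\nu=r^{-1}(h/r)^{p-\delta},
\]
and $\dH(\Gamma_h(t),\Sigma_j(t))\le r$ on $[t_j,t_{j+1}]$.
\end{theorem}

Together, these theorems give the third main result.

\begin{theorem}\label{THM3}
Let $\theta,\delta\in(0,1)$, let $r=h^\theta$, and let $h$ be sufficiently small.

{\rm(a)} If $\theta=p/(p+2)$, then $|w(\cdot,t)|\le Ch^{\theta-\delta}$ on $\Gamma_h(t)$ for all $t\in[0,T]$. No assumption on the singularities is needed.

{\rm(b)} Assume that the level set flow has cylindrical singularities and that
\[
q:=p-(p+1)\theta-\delta\ge k+\tfrac12 .
\]
Let $\I\subset[0,T]$ be a compact set of regular times. Then for all $t_j\in\I$ the surface $\Sigma_j$ is a normal graph over $\Gamma(t_j)$, and
\begin{equation}\label{main}
\dH(\Sigma_j,\Gamma(t_j))\le Ch^q,\qquad
\dH(\Gamma_h^j,\Gamma(t_j))\le C(h^{k+1}+h^q).
\end{equation}
In particular, for variant {\rm(P)} with $k\ge2$, $\theta<\frac{k-1}{2k+1}$ and $\delta$ small, the error has the optimal order:
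\[
\dH(\Gamma_h^j,\Gamma(t_j))\le Ch^{k+1}.
\]
The constants are independent of $h$ and $j$.
\end{theorem}

For small $\theta$ and $\delta$, the exponent $q$ is arbitrarily close to $p$. Hence linear elements and variant (I) converge with order $k+1-\epsilon$, and the smooth surfaces $\Sigma_j$ of variant (P) converge with order $2k-\epsilon$. The next two sections contain the proofs.

\section{Proof of Theorem \ref{THM1}}

\subsection{Proof of part (a)}

We use the avoidance principle \cite{ES,Ilm}: the distance between two disjoint closed sets which move by level set flow, one of them compact, does not decrease. Let $a=R+\nu T$. At $t=0$, the set $\{w\ge a\}$ has distance at least $a$ from the complement of $D_0(0)$. By avoidance and \eqref{ball}, applied with radii larger than or equal to $R$, the set $\{w(\cdot,t)\ge a\}$ has distance at least $a-\nu t_j\ge R$ from the complement of $D_j(t)$. In the same way, $\{w(\cdot,t)\le-a\}$ has distance at least $R$ from $D_j(t)$. This proves (a).

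\subsection{The arrival time near a singularity}

For the rest of this section we assume (A1)--(A3).

\begin{lemma}\label{arrival}
Near a singular point, the function $\phi$ in {\rm(A2)} is $C^{1,1}$, and $\nabla\phi(x)=0$ if and only if $(x,\phi(x))\in\Sing$. Elsewhere $\phi$ is smooth, $|\nabla\phi|=1/|H|$ and $G[\phi]=-1$. If $x_i$ tends to a critical point and $\rho_i=|\nabla\phi(x_i)|>0$, then a subsequence of the blow-ups
\[
\phi_i(z)=\rho_i^{-2}\big(\phi(x_i+\rho_iz)-\phi(x_i)\big)
\]
converges to a function $\Phi$ in $C^1_{\rm loc}(\R^{d+1})$, and smoothly on $\{\nabla\Phi\neq0\}$. Moreover:
\begin{enumerate}
\item[\rm(i)] $|\nabla\Phi|$ has a positive lower bound on $\{\Phi\le0\}$.
\item[\rm(ii)] For every $K$ there is a smooth curve $\gamma:[-\ell,0]\to\R^{d+1}$, $\ell>0$, such that $\gamma(0)=0$, $\Phi(\gamma(t))=t$ and $|\nabla\Phi(\gamma(-\ell))|>K$.
\end{enumerate}
\end{lemma}

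\begin{proof}
By (A3), $H\ne0$ at the regular points near $\Sing$. At these points $\phi$ is therefore smooth, $|\nabla\phi|=1/|H|$ and $G[\phi]=-1$, and (A3) gives
\begin{equation}\label{scale}
|\nabla^l\phi|\le C_l|\nabla\phi|^{2-l}\qquad\mbox{for }l\ge2 .
\end{equation}
Extend $\nabla\phi$ by zero to the singular points. This vector field is continuous by (A3), and hence Lipschitz by \eqref{scale}. By (A1), almost every line in a given direction misses the spatial projection of $\Sing$. Integration along these lines shows that the field is the gradient of $\phi$ everywhere. The convergence of $\phi_i$ now follows from \eqref{scale}.

Let $N_t$, $t\le0$, be the limit flow in (A3). Clearly $N_t\subset\{\Phi=t\}$. Comparison with shrinking spheres gives
\begin{equation}\label{spheres}
\dist(x,\Gamma(s))\le\sqrt{2d(t-s)}\qquad\mbox{for }x\in\Gamma(t),\ s\le t .
\end{equation}
If $\Phi(z)=t\le0$, then by \eqref{spheres} the point $z$ is within $o(1)$ of the rescaled flow at time $\min(\phi_i(z),0)$, so $z\in N_t$. Thus $N_t=\{\Phi=t\}$, and (i) holds because $H$ is bounded on the limit flow.

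If $|\nabla\Phi|\le K$ on $\{\Phi<0\}$, then $\dist(0,N_t)\ge|t|/K$, which contradicts \eqref{spheres} as $t\to-\infty$. So $|\nabla\Phi|>K$ at a point of some $N_{-\ell}$. By (i), the flow of $\nabla\Phi/|\nabla\Phi|^2$ identifies all the $N_t$ with the connected manifold $N_0$. This gives (ii).
\end{proof}

Near a singular point, one of the two functions $\pm(\phi(x)-t)$ has the sign of $w$. We patch these functions, smooth defining functions near regular points, and the constants $\pm1$ away from $\M$, by a partition of unity in which only functions of the first kind are used near $\Sing$. The result is a $C^{1,1}$ function $b$ on $\R^{d+1}\times[0,T]$, equal to $-1$ outside a compact set, with the following properties:
\begin{itemize}
\item $b$ has the same sign as $w$, and $b=\pm(\phi(x)-t)$ near each singular point.
\item Near each regular point, $b$ is smooth and $\nabla b\ne0$. Since $\partial_tb-G[b]$ vanishes on $\M$, it is $O(|b|)$ there.
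\end{itemize}
Here $\nabla$ is the spatial gradient. By compactness, $|\nabla b|$ is comparable to $\rho$ on $\M$, and $\dist(P,\M)\le C|b(P)|$ whenever $|b(P)|$ is small.

\subsection{A comparison lemma}

Consider an $(R,\nu)$-flow with $\nu>0$, and put $Z_j(t)=\R^{d+1}\setminus D_j(t)$. For a smooth function $a(t)\ge0$, let $Z[a]$ be the closed set of all $(x,t)$ such that, for some $j$,
\[
t\in[t_j,t_{j+1}]\quad\mbox{and}\quad\dist(x,Z_j(t))\le a_j(t):=a(t)+\nu(t-t_j).
\]
We call such a point \emph{reached} if $j$ can be chosen with $t>t_j$. In this case $x=y+a_j(t)e$ with $y\in Z_j(t)$ and $|e|\le1$. Following $y$ backward in time, we see that a reached point is the endpoint of a Lipschitz path $(x(s),s)$, $s\le t$, in $Z[a]$.

\begin{lemma}\label{touch}
Let $P=(x,t)\in Z[a]$ with $t>0$.
\begin{enumerate}
\item[\rm(i)] If $a\ge R$, then $P$ is reached. If $a=0$, then every closed ball of radius $R$ containing $x$ contains a point $x'$ such that $(x',t)$ is a reached point of $Z[0]$.
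\item[\rm(ii)] Let $P$ be reached and let $f$ be $C^2$ near $P$ with $\nabla f(P)\ne0$. If $f\le f(P)$ at all points of $Z[a]$ near $P$ with time at most $t$, then
\begin{equation}\label{sub}
\partial_tf-G[f]\ge-(\nu+a'(t))|\nabla f|\quad\mbox{at }P.
\end{equation}
\item[\rm(iii)] Let $a=0$. Suppose that on $\overline B(x,2R)\times\{t\}$ the function $f$ is $C^2$ with $R|\nabla^2f|<|\nabla f(P)|$, and that $f\le f(P)$ at the points of $Z[0]$ in this set. Then $P$ is reached.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We only need to consider $t=t_j$. By \eqref{ball}, for every $R'\ge R$ and every point $y$,
\[
\dist(y,Z_j(t_j))\le R'\quad\Longrightarrow\quad\dist(y,Z_{j-1}(t_j))\le R'+\nu(t_j-t_{j-1}).
\]
For the first claim take $y=x$ and $R'=a(t_j)$. For the second take $R'=R$, let $y$ be the center of the ball, and let $x'$ be a point of the ball nearest to $Z_{j-1}(t_j)$.

(ii) Write $x=y+a_j(t)e$ as above. The ball $\overline B(y,a_j(t))$ lies in the time slice of $Z[a]$, and $x$ is not an interior point of this slice. Hence $e=\nabla f(P)/|\nabla f(P)|$ and $y\in\Sigma_j(t)$. The function $(y',s)\mapsto f(y'+a_j(s)e,s)$ on the smooth flow $\Sigma_j(s)$, $s\le t$, has a local maximum at $(y,t)$. So $e$ is normal to $\Sigma_j(t)$ at $y$, and $\partial_s^\bullet-\Delta_{\Sigma_j}$ applied to this function is nonnegative there. Its value is $\partial_tf+a_j'|\nabla f|-G[f]$.

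(iii) Let $e=\nabla f(P)/|\nabla f(P)|$. For $x'\in\overline B(x+Re,R)$ we have $e\cdot(x'-x)\ge|x'-x|^2/(2R)$. By Taylor's formula, $f(x',t)>f(P)$ unless $x'=x$. So the point given by (i) for this ball is $x$.
\end{proof}

\subsection{The weighted estimate}

For an integer $i\ge1$ and $\sigma>0$, define
\[
\vartheta_i=i^{-2}e^{-iT},\qquad\varrho=\max(|\nabla b|,\sigma),\qquad
W=i^{-1}e^{i(t-T)}\sigma^{E+2}\varrho^{-E}.
\]

\begin{proposition}\label{prop}
There exists $i$ such that, for all $\sigma\le\vartheta_i$, every $(R,\nu)$-flow with $R=\vartheta_i\sigma$ and $\nu=\vartheta_i\sigma^{E+2}$ satisfies $b<W$ on $Z[0]$.
\end{proposition}

\begin{proof}
Suppose that there is a counterexample for every $i$. We omit the index $i$ from $\sigma,R,\nu,\varrho,W$ and $Z[a]$. Let $s_i>0$ be the first time at which $b\ge W$ somewhere on $Z[0]$, and put $\mathcal Z_i=Z[0]\cap\{t\le s_i\}$. Let $P_i=(x_i,s_i)$ maximize $b/W$ on $\mathcal Z_i$, and write $b_i=b(P_i)$ and $\varrho_i=\varrho(P_i)$. Then
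\begin{align}
b&\le b_i\,e^{i(t-s_i)}(\varrho_i/\varrho)^E\quad\mbox{on }\mathcal Z_i,\label{env}\\
b_i&\ge W(P_i)\ge i\nu\varrho_i^{-E}=iR\sigma(\sigma/\varrho_i)^E.\label{low}
\end{align}
Reached points of $\mathcal Z_i$ are limits of earlier points, so they satisfy $b\le W\le\sigma^2/i$. By Lemma \ref{touch}(i) and the Lipschitz continuity of $\nabla b$,
\begin{equation}\label{small}
b\le\sigma^2/i+R\varrho+CR^2\le C\varrho^2/i\quad\mbox{on }\mathcal Z_i .
\end{equation}
In particular $b_i\to0$, and a subsequence of $P_i$ converges to a point $P_\infty\in\M$. Also $\nu=o(b_i)$ by \eqref{low}. After passing to a further subsequence, one of three cases occurs.

\medskip\noindent{\bf Case 1: $P_\infty$ is regular.}
For large $i$, the function $\varrho=|\nabla b|$ is smooth and bounded below in a fixed neighborhood of $P_\infty$. By \eqref{env}, the function $f=b-b_ie^{i(t-s_i)}(\varrho_i/\varrho)^E$ has its maximum over $\mathcal Z_i$ at $P_i$. Since $R\to0$, parts (iii) and (ii) of Lemma \ref{touch} apply and give
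\[
-C\nu\le(\partial_tf-G[f])(P_i)\le Cb_i-ib_i .
\]
This is impossible for large $i$.

\medskip\noindent{\bf Case 2: $P_\infty$ is singular and $\varrho_i/\sigma$ is bounded.}
Now $R\sigma=o(b_i)$ by \eqref{low}. Let $a(t)=R(2-t/T)$, so that $\nu+a'<0$ for large $i$. Fix $K$ with $(2\varrho_i/(K\sigma))^E\le1/2$ for all $i$, and let $Q_i$ maximize $b$ on the compact set
\[
\{P\in Z[a]:\ t\le s_i,\ b(P)\ge0,\ |\nabla b(P)|\le K\sigma\},
\]
which contains $P_i$. Each point $P$ of this set is within $2R$ of a point $P'\in\mathcal Z_i$ with the same time, and $b(P)\le b(P')+CR\sigma$. If $|\nabla b(P)|=K\sigma$, then $\varrho(P')\ge K\sigma/2$, and \eqref{env} gives $b(P)\le b_i/2+o(b_i)$. Therefore $|\nabla b(Q_i)|<K\sigma$, and $Q_i$ is a local maximum of $b$ on $Z[a]\cap\{t\le s_i\}$.

Both $b(Q_i)$ and $\nabla b(Q_i)$ tend to zero, so $Q_i$ approaches $\Sing$. Fix a large $i$ and write $Q_i=(y,s)$. Then $b=\pm(\phi-t)$ near $Q_i$, and $Q_i$ is reached by Lemma \ref{touch}(i). Each of the following possibilities is contradictory.
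\begin{itemize}
\item If $\nabla\phi(y)\ne0$, then $\partial_tb-G[b]=0$ at $Q_i$, while the right-hand side of \eqref{sub} is positive.
\item If $\nabla\phi(y)=0$ and $b=\phi-t$, then $b$ increases when we go backward from $Q_i$ along a Lipschitz path in $Z[a]$.
\item If $\nabla\phi(y)=0$ and $b=t-\phi$, then $\phi\ge\phi(y)$ near $y$ on a closed ball containing $y$. By (A1) and Lemma \ref{arrival}, $\lambda^{-2}(\phi(y+\lambda z)-\phi(y))$ converges locally uniformly, along a sequence $\lambda\to0$, to the arrival time $-|z'|^2/(2j)$ of a cylinder, where $z'$ is the projection of $z$ onto a subspace of dimension $j+1$. This function would have to be nonnegative on a half-space.
\end{itemize}

\noindent{\bf Case 3: $P_\infty$ is singular and $\varrho_i/\sigma\to\infty$.}
Let $b=\varsigma(\phi-t)$, $\varsigma=\pm1$, on a compact neighborhood $\mathcal N$ of $P_\infty$. Then $\varrho_i=|\nabla\phi(x_i)|\to0$. Put $\mathcal A_i=\mathcal Z_i\cap\mathcal N\cap\{b\ge0\}$.

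\emph{Choice of a point where $b$ is almost maximal.} Fix $L$ and let $(x,t)\in\mathcal A_i$ with $|x-x_i|\le L\varrho_i$. By \eqref{small},
\begin{equation}\label{past}
\phi(x)-\phi(x_i)=t-s_i+\varsigma(b(x,t)-b_i)\le o(\varrho_i^2).
\end{equation}
Lemma \ref{arrival}(i), applied at $x_i$, gives a constant $c\in(0,1)$, independent of $L$, such that $|\nabla\phi(x)|\ge c\varrho_i$ at all such points when $i$ is large. By a diagonal argument this remains true with $L=L_i^2$, for integers $L_i\to\infty$ with $L_i^2\varrho_i\to0$. Let $M_i(L)$ be the maximum of $b$ over the points of $\mathcal A_i$ with $|x-x_i|\le L\varrho_i$. By \eqref{env}, $b_i\le M_i(0)\le M_i(L_i^2)\le c^{-E}b_i$. So there is an integer $0\le l<L_i$ with
\[
M_i((l+1)L_i)\le c^{-E/L_i}M_i(lL_i).
\]
Let $Q_i=(y_i,s_i')$ attain $M_i(lL_i)$, and put $\beta_i=b(Q_i)$ and $\rho_i=|\nabla\phi(y_i)|$. Then $\beta_i\ge b_i$. Hence $c\varrho_i\le\rho_i\le\varrho_i$ by \eqref{env}, and $\epsilon_i:=\beta_i/\rho_i^2\to0$ by \eqref{small}.

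From now on $z=(x-y_i)/\rho_i$, and $\phi_i\to\Phi$ denotes the blow-up at $y_i$. For $(x,t)\in\mathcal A_i$ with $t\le s_i'$ and $z$ in a fixed bounded set, we have uniformly
\begin{equation}\label{three}
b(x,t)\le(1+o(1))\beta_i,\qquad b(x,t)\le(c|\nabla\phi_i(z)|)^{-E}\beta_i,\qquad\phi_i(z)\le o(1).
\end{equation}
These follow from the choice of $Q_i$, from \eqref{env}, and from the computation \eqref{past}, respectively.

\emph{A barrier.} We use the barrier from Nirenberg's proof of the strong maximum principle \cite{Nir}. Let $\nabla^\top$ be the part of the gradient orthogonal to $\nabla\Phi$. The linearization of $G$ at $\Phi$ is
\[
\mathcal L\zeta=\Delta\zeta-\frac{\nabla^2\zeta(\nabla\Phi,\nabla\Phi)+2\nabla^2\Phi(\nabla\Phi,\nabla^\top\zeta)}{|\nabla\Phi|^2}.
\]
Take $\gamma$ from Lemma \ref{arrival}(ii) with $(cK)^{-E}=1/2$, and extend it smoothly to small positive $t$ with $\Phi(\gamma(t))=t$. For $\eta>0$ define
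\[
g(z)=\eta^2-|z-\gamma(\Phi(z))|^2,\qquad\mathcal T=\{z:\ -\ell\le\Phi(z)\le\eta,\ g(z)\ge0\}.
\]
Fix $\eta$ so small that $\nabla\Phi\ne0$ on the compact set $\mathcal T$, that $|\nabla\Phi|>K$ on $\mathcal T\cap\{\Phi=-\ell\}$, and that $|\nabla^\top g|\ge\eta$ on $\mathcal T\cap\{g=0\}$. The last condition can be met because $z$ and $\gamma(\Phi(z))$ lie on the same level set, so that the normal part of their difference is $O(\eta^2)$. Since $\mathcal L\Phi=-1$ and $\nabla^\top\Phi=0$,
\[
\mathcal L(e^{-\lambda\Phi}g^2)=e^{-\lambda\Phi}\big(\lambda g^2+2g\,\mathcal Lg+2|\nabla^\top g|^2\big).
\]
This is positive on $\mathcal T$ for large $\lambda$. A positive multiple $\zeta$ of $e^{-\lambda\Phi}g^2$ therefore satisfies $0\le\zeta\le1/3$ and $\mathcal L\zeta>0$ on $\mathcal T$, and $\zeta(0)>0$.

\emph{The contradiction.} Let $P_i'$ maximize $f=b+\beta_i\zeta(z)$ over the points of $\mathcal Z_i\cap\mathcal N$ with $t\le s_i'$ and $z\in\mathcal T$. Then $f(P_i')\ge f(Q_i)=(1+\zeta(0))\beta_i$, so $b(P_i')\ge2\beta_i/3$ and $P_i'\in\mathcal A_i$. Along a subsequence, the $z$-coordinate of $P_i'$ converges to some $z_*$. The three inequalities in \eqref{three} give, in this order,
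\[
\zeta(z_*)\ge\zeta(0)>0,\qquad|\nabla\Phi(z_*)|<K,\qquad\Phi(z_*)\le0 .
\]
So $z_*$ is an interior point of $\mathcal T$. Moreover $P_i'\to P_\infty$. Within spatial distance $2R=o(\rho_i)$ of $P_i'$, the function $f$ is smooth, $|\nabla^2f|\le C$, and $|\nabla f|$ is comparable to $\rho_i$. Parts (iii) and (ii) of Lemma \ref{touch} thus apply at $P_i'$. As $G$ is odd and $G[\phi_i]=-1$, they give
\[
-C\nu\le\partial_tf-G[f]=-\varsigma-\varsigma\,G[\phi_i+\varsigma\epsilon_i\zeta]
=-\epsilon_i\big(\mathcal L\zeta(z_*)+o(1)\big).
\]
This is impossible, because $\epsilon_i\ge b_i$ for large $i$ and $\nu=o(b_i)$.
\end{proof}

\subsection{Proof of part (b)}

Condition \eqref{ball} is symmetric in the two sides of the surface, and the last proof allows both signs in $b=\pm(\phi-t)$. It therefore also applies to $-b$ and the compact sets $Z_j(t)=\overline{D_j(t)}$.

Let $\sigma=R+\nu^{1/(E+2)}$ be small. After increasing $R$ and $\nu$, we can apply each of the two versions of Proposition \ref{prop} with $\sigma/\vartheta_i$ in place of $\sigma$. For $P=(x,t)$ as in the theorem, this gives
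\[
|b(P)|\le C\sigma^{E+2}\max(|\nabla b(P)|,\sigma)^{-E}\le C\sigma^2 .
\]
Let $Q\in\M$ be nearest to $P$. Then $|P-Q|\le C|b(P)|$ and $\rho(Q)\le C|\nabla b(Q)|\le C(|\nabla b(P)|+\sigma^2)$. This proves \eqref{weighted}.

Near $\I$ the flow is smooth and $\rho$ is bounded below. If $E+2\ge N$, then \eqref{weighted} shows that $\Sigma_j(t)$ and $D_j(t)\triangle\Omega(t)$ lie within $\epsilon=C(R^N+\nu)$ of $\Gamma(t)$ for $t\in\I$. For $y\in\Gamma(t)$, the two points $y\pm2\epsilon n(y)$ then lie on different sides of $\Sigma_j(t)$, so $\dist(y,\Sigma_j(t))\le2\epsilon$. This proves \eqref{regular}.\hfill$\square$

\section{Proof of Theorem \ref{THM2} and Theorem \ref{THM3}}

\subsection{Basic settings}\label{settings}

We analyze one step of the algorithm. By parabolic scaling we may assume that $r=1$ and $t_j=0$, so that $h$ stands for $h/r$. Thus $D=D_j$ is $1$-regular with boundary $\Sigma$, and the step has length $\tau\in[\tau_0/2,\tau_0]$. The area of $\Sigma$ may now be arbitrarily large. For this reason we cannot quote the estimates of \cite{KLL,LT}, and we prove local ones. Until Section \ref{final}, constants depend only on $d$, $k$ and $\delta$ unless stated otherwise.

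Let $X:\Sigma\times[0,\tau]\to\R^{d+1}$ be the exact flow map, with surfaces $\Sigma(t)=\partial D(t)$, and regard $u=(n,H)$ as a function on $\Sigma$. The second fundamental form $A$ of $\Sigma$ has $m-2$ bounded derivatives. By the maximum principle estimates for $|\nabla^lA|^2$ \cite{Huisken,EH}, the flow exists if $\tau_0$ is small, and
\begin{equation}\label{exact}
\|X-\id\|_{C^{m-4}}\le Ct,\qquad\|u\|_{C^{m-4}}+\|\partial_tu\|_{C^{m-4}}\le C,\qquad|\nabla^lA|\le C_lt^{-l/2}\ \mbox{ for all }l.
\end{equation}
Since $D$ is $1$-regular, the first bound shows that $\Sigma(t)$ stays embedded for small $\tau_0$. We may assume that $\|X-\id\|_{C^1}\le1/400$.

In Sections \ref{settings}--\ref{dual}, $\nabla$ is the gradient on $\Sigma$, and integrals are over $\Sigma$ unless indicated. Let $g$ be the metric induced by $X$, and put
\[
J=\sqrt{\det g},\qquad a=Jg^{-1},\qquad f=(a\nabla n:\nabla n)\,u,\qquad v(u)=-Hn .
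\]
Define $J_h,a_h,f_h$ by the same formulas from $X_h$ and $u_h$. Let $\xi=X_h-X$ and $\eta=u_h-u$. We pull \eqref{system} and \eqref{FEM} back to $\Sigma$ and subtract. Since $v$ is a quadratic form, we obtain
\begin{align}
&\partial_t\xi=v'(u)\eta+v(\eta)+\varpi,\qquad\mbox{where }\varpi:=(\Pi_h-1)v(u_h),\label{errx}\\
&B(\chi):=\int(J_h\partial_tu_h-J\partial_tu-f_h+f)\cdot\chi+(a_h\nabla u_h-a\nabla u):\nabla\chi=0\qquad\forall\,\chi\in V_h^{d+2}.\label{erru}
\end{align}

The $L^2$ projection on a quasi-uniform mesh is stable in $L^\infty$ \cite{DDW}. The constant does not depend on the area of $\Sigma$, because the entries of the inverse mass matrix decay exponentially at the mesh scale. Hence, in both variants,
\begin{equation}\label{approx}
\|\varphi-\Pi_h^0\varphi\|_{L^\infty}+h\|\nabla(\varphi-\Pi_h^0\varphi)\|_{L^\infty}\le Ch^{k+1}\|\nabla\varphi\|_{C^k}.
\end{equation}

For an arbitrary center $x_0\in\R^{d+1}$ we use the weight $\omega(x)=\exp(-\sqrt{1+|x-x_0|^2}\,)$ and the norms
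\[
\|\varphi\|^2=\int\omega|\varphi|^2,\qquad\|\varphi\|_1^2=\|\varphi\|^2+\|\nabla\varphi\|^2 .
\]
The area of $\Sigma$ in any unit ball is bounded, so $\int\omega\le C$. Each derivative of $\omega$ in $\R^{d+1}$ is bounded by a multiple of $\omega$. Let $\varphi\in V_h$. On an element $K$, we may subtract from $\omega$ its value at a point of $K$ without changing $(I_h-1)(\omega\varphi)$. The $W^{1,\infty}$ stability of $I_h$ and inverse inequalities then give
\begin{equation}\label{super}
\|(I_h-1)(\omega\varphi)\|_{L^2(K)}+h\|\nabla(I_h-1)(\omega\varphi)\|_{L^2(K)}\le Ch\|\omega\varphi\|_{L^2(K)} .
\end{equation}
If $h$ is small and $J_h$ is bounded above and below, testing with $\chi=I_h(\omega\varphi)$ shows that
\begin{equation}\label{mass}
\int J_h\varphi\chi=\int g_0\chi+g_1\cdot\nabla\chi\quad\forall\,\chi\in V_h
\qquad\Longrightarrow\qquad\|\varphi\|\le C(\|g_0\|+h^{-1}\|g_1\|).
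\end{equation}

\subsection{Local energy estimates}

\begin{lemma}\label{energy}
If $\tau_0$ and $h$ are sufficiently small, then \eqref{FEM} has a solution on $[0,\tau]$ with $\|\xi\|_{W^{1,\infty}}+\|\eta\|_{L^\infty}\le1/4$. For every center $x_0$,
\[
\sup_{[0,\tau]}\big(\|\eta\|^2+\|\xi\|_1^2\big)+\int_0^\tau\big(\|\nabla\eta\|^2+\|\partial_t\xi\|_1^2+h^2\|\partial_t\eta\|^2+h^{-2}\|\varpi\|^2\big)\,dt\le Ch^{2k}.
\]
\end{lemma}

\begin{proof}
The functions $e_x=X_h-\Pi_h^0X$ and $e_u=u_h-\Pi_h^0u$ vanish at $t=0$. We work on the largest interval $[0,t_*]\subset[0,\tau]$ on which the ODE system \eqref{FEM} has a solution with
\begin{equation}\label{boot}
\|e_x\|_{W^{1,\infty}}+\|e_u\|_{L^\infty}\le\epsilon_0 ,
\end{equation}
where $\epsilon_0\le1/8$ is chosen below. On this interval $J_h$ and $a_h$ are bounded and uniformly positive. Put $\mathcal E=h^k+\|e_x\|_1+\|e_u\|_1$.

Write $v(u_h)=v(u)+v_1$ with $v_1=v'(u)\eta+v(\eta)$. On each element,
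\[
\|(I_h-1)v_1\|_{L^\infty(K)}+h\|\nabla(I_h-1)v_1\|_{L^\infty(K)}\le Ch\|\eta\|_{W^{1,\infty}(K)}\le Ch\big(h^k+|K|^{-1/2}\|e_u\|_{H^1(K)}\big).
\]
This gives $\|\varpi\|+h\|\nabla\varpi\|\le Ch\mathcal E$ in variant (I). In variant (P) we have $\varpi=(\Pi_h-1)(1-I_h)v(u_h)$, and the same bound follows from \eqref{mass} and the inverse inequality. By \eqref{errx} and \eqref{approx},
\begin{equation}\label{vel}
h^{-1}\|\varpi\|+\|\partial_t\xi\|_1+\|\partial_te_x\|_1\le C\mathcal E .
\end{equation}

Equation \eqref{erru} can be written as
\begin{equation}\label{eu}
\int J_h\partial_te_u\cdot\chi+a_h\nabla e_u:\nabla\chi=\int r_0\cdot\chi+r_1:\nabla\chi ,
\end{equation}
with $r_0=f_h-f+J\partial_tu-J_h\Pi_h^0\partial_tu$ and $r_1=a\nabla u-a_h\nabla\Pi_h^0u$. By \eqref{approx} and \eqref{boot},
\[
|r_0|\le C\big(h^k+|\nabla e_x|+|e_u|+|\nabla e_u|+|\nabla e_u|^2\big),\qquad|r_1|\le C(h^k+|\nabla e_x|).
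\]
Since $|\nabla e_u|\le Ch^{-1}$, \eqref{mass} yields $h\|\partial_te_u\|\le C\mathcal E$.

Now take $\chi=I_h(\omega e_u)$ in \eqref{eu}. By \eqref{super} and the last bound, replacing $\chi$ and $\nabla\chi$ on the left by $\omega e_u$ and $\omega\nabla e_u$ causes an error of at most $C\mathcal E\|e_u\|$. Since $|\partial_tJ_h|\le C(1+|\nabla\partial_t\xi|)$, we also have $\int\omega|\partial_tJ_h||e_u|^2\le C\mathcal E\|e_u\|$. For the quadratic term in $r_0$ we use $|\chi|\le C\epsilon_0\omega$. This gives
\[
\frac{d}{dt}\int\omega J_h|e_u|^2+c\|\nabla e_u\|^2\le C\epsilon_0\|\nabla e_u\|^2+C\mathcal E\|e_u\|+C(h^k+\|e_x\|_1)\|e_u\|_1 .
\]
Fix $\epsilon_0$ with $C\epsilon_0\le c/2$, and add the inequality $\frac{d}{dt}\|e_x\|_1^2\le C\mathcal E\|e_x\|_1$ from \eqref{vel}. The inequalities of Young and Gronwall give
\[
\|e_u(t)\|^2+\|e_x(t)\|_1^2+\int_0^t\|\nabla e_u\|^2\le Ct\,h^{2k}.
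\]
The center $x_0$ is arbitrary. By the inverse inequality, the left-hand side of \eqref{boot} is therefore at most $C\sqrt{\tau_0}\,h^{k-d/2}$. Since $2k\ge d$, this is at most $\epsilon_0/2$ for small $\tau_0$. Hence $t_*=\tau$, and the lemma follows from \eqref{approx}, \eqref{vel} and the bound for $\partial_te_u$.
\end{proof}

The constant $\tau_0$ is fixed from now on.

\subsection{A negative-norm estimate}\label{dual}

Let $\mu=k+d+1$, and let $n_{\Gamma_h}$ be the unit normal of $\Gamma_h(\tau)$ with the orientation induced by $X_h$.

\begin{lemma}\label{flux}
For every smooth vector field $V$ supported in a ball $B(x_0,1)$,
\[
\Big|\int_{\Gamma_h(\tau)}V\cdot n_{\Gamma_h}-\int_{\Sigma(\tau)}V\cdot n\Big|\le Ch^p\|V\|_{C^{\mu+1}}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{neg}
\Big|\int\xi(\tau)\cdot y_\tau\Big|\le Ch^p\qquad\mbox{if }\|y_\tau\|_{C^\mu}\le1\mbox{ and }{\rm supp}\,y_\tau\subset\Sigma\cap B(x_0,2).
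\end{equation}
Linearize $B(z)$ in $(\xi,\eta)$ and integrate by parts in space. This gives
\[
B'(z)=\int J\partial_t\eta\cdot z+a\nabla\eta:\nabla z+\eta\cdot\mathcal P_1z+\xi\cdot\mathcal P_2z ,
\]
where $\mathcal P_l$ is a linear differential operator of order $l$ whose coefficients are bounded in $C^\mu$ by \eqref{exact}. Consider the dual system
\begin{equation}\label{adjoint}
-\partial_t(Jz)-\nabla\cdot(a\nabla z)+\mathcal P_1z=v'(u)^\top y,\qquad\partial_ty=\mathcal P_2z,\qquad z(\tau)=0,\quad y(\tau)=y_\tau .
\end{equation}
For given $y$, the standard parabolic energy estimate for the first equation is
\[
\|z(t)\|_{H^{\mu+1}}^2+\int_t^\tau\|z\|_{H^{\mu+2}}^2\le C\int_t^\tau\|y\|_{H^\mu}^2 .
\]
The second equation gives $\|y(t)\|_{H^\mu}^2\le2\|y_\tau\|_{H^\mu}^2+C\int_t^\tau\|z\|_{H^{\mu+2}}^2$. The constants depend only on bounds for the coefficients and for the local geometry of $\Sigma$. Hence Picard iteration solves \eqref{adjoint}, and Gronwall's inequality bounds the solution. The pair $(z/\omega,y/\omega)$ solves a system of the same form, with terminal data bounded in $H^\mu$. Since $\mu>k+1+d/2$, the local Sobolev inequality gives
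\begin{equation}\label{zy}
|\partial_tz|+|\nabla^lz|+|\nabla^ly|\le C\omega\qquad\mbox{for }0\le l\le k+1 .
\end{equation}

By \eqref{erru}, \eqref{zy} and Lemma \ref{energy},
\[
\Big|\int_0^\tau B(z)\Big|=\Big|\int_0^\tau B(z-I_hz)\Big|\le C\int_0^\tau\Big(h^{k+1}\big(\|\partial_t\eta\|+\|\nabla\eta\|^2\big)+h^k\big(\|\eta\|_1+\|\xi\|_1\big)\Big)\le Ch^{2k}.
\]
The functions $\eta$ and $\nabla\xi$ are bounded, and $f$ is a quadratic polynomial in $\nabla u$. So Taylor's formula gives
\[
B(z)-B'(z)=\int(J_h-J)\,\partial_t\eta\cdot z+O\big(\|\eta\|_1^2+\|\xi\|_1^2\big).
\]
In the first term we integrate by parts in time, using $|J_h-J|\le C|\nabla\xi|$ and $|\partial_t(J_h-J)|\le C(|\nabla\xi|+|\nabla\partial_t\xi|)$. By Lemma \ref{energy}, its time integral is $O(h^{2k})$. Therefore $\int_0^\tau B'(z)=O(h^{2k})$. On the other hand, \eqref{adjoint} and \eqref{errx} give
\[
\int_0^\tau B'(z)=\int\xi(\tau)\cdot y_\tau-\int\big(\xi(0)\cdot y(0)+\eta(0)\cdot z(0)\big)-\int_0^\tau\!\!\int(v(\eta)+\varpi)\cdot y .
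\]
The term with $v(\eta)$ is $O(h^{2k})$. The initial terms and the term with $\varpi$ are $O(h^{k+1})$, which proves \eqref{neg} for variant (I). In variant (P), $\xi(0)$ and $\eta(0)$ are orthogonal to $V_h$, so the initial terms are $O(h^{2k+2})$. Also $J_h\varpi$ is orthogonal to $V_h$, so
\[
\Big|\int\varpi\cdot y\Big|=\Big|\int\varpi\cdot\big(y-J_hI_h(y/J)\big)\Big|\le C\|\varpi\|\big(h^{k+1}+\|\nabla\xi\|\big).
\]
The time integral of this is $O(h^{2k+1})$. This proves \eqref{neg} for variant (P).

For a Lipschitz map $Y:\Sigma\to\R^{d+1}$, let $\mathbf n(\nabla Y)$ be the cross product of its $d$ derivatives in an oriented orthonormal frame. The flux of $V$ through $Y$ is $\int V(Y)\cdot\mathbf n(\nabla Y)$. Put $Y_s=X(\tau)+s\xi(\tau)$. By Stokes' theorem, applied to smooth approximations of $\xi(\tau)$, the difference in the lemma equals
\[
\int_0^1\!\!\int({\rm div}\,V)(Y_s)\,\xi(\tau)\cdot\mathbf n(\nabla Y_s)\,ds
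=\int({\rm div}\,V)(Y_0)\,\xi(\tau)\cdot\mathbf n(\nabla Y_0)+O\big(\|V\|_{C^2}\|\xi(\tau)\|_1^2\big).
\]
The lemma now follows from \eqref{neg} and Lemma \ref{energy}.
\end{proof}

\subsection{Reconstruction}

Let $\ell_0=1/100$ and $U=\{|\sd_D|<\ell_0/2\}$. Choose a maximal $\ell_0/2$-separated set of points $x_\alpha\in\Sigma$, and a partition of unity $\chi_\alpha$ on $U$ with ${\rm supp}\,\chi_\alpha\subset B(x_\alpha,2\ell_0)$ and uniformly bounded derivatives. For each $\alpha$ we use coordinates $(x',x_{d+1})$ centered at $x_\alpha$, with the last axis along the outer normal of $\Sigma$. In the cylinder $\{|x'|,|x_{d+1}|<4\ell_0\}$, the set $D(\tau)$ is the region below the graph of a function $\psi_\alpha(x')$ with $|\psi_\alpha|\le\ell_0$. Since $\tau\ge\tau_0/2$, the last estimate in \eqref{exact} bounds the derivatives of $\psi_\alpha$ of \emph{every} order.

Put $M=d+m+\mu+2$ and $\kappa=h^{\delta/(2M)}$, and fix an integer $N\ge2Mp/\delta$. Let $\Theta$ be a smooth function supported in the unit ball of $\R^d$, with integral one and vanishing moments of orders $1,\dots,N$, and let $\Theta_\kappa=\kappa^{-d}\Theta(\cdot/\kappa)$. Let $\iota\in C_c^\infty(-2\ell_0,2\ell_0)$ satisfy $\iota(s)=s$ for $|s|\le\ell_0$. Step 2 of the algorithm computes
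\begin{align}
\tilde\psi_\alpha(x')&=\int_{\Gamma_h(\tau)}\Theta_\kappa(x'-y')\,\iota(y_{d+1})\,(n_{\Gamma_h}(y))_{d+1}\,dS(y)\qquad\mbox{for }|x'|\le2\ell_0,\label{filter}\\
\tilde D&=(D\setminus U)\cup\{x\in U:\tilde F(x)>0\},\qquad\tilde F=\sum_\alpha\chi_\alpha\,\big(\tilde\psi_\alpha(x')-x_{d+1}\big).\label{blend}
\end{align}

\begin{lemma}\label{recon}
Let $\epsilon=\frac12\tau_0h^{p-\delta}$. For small $h$ we have $\{\sd_{D(\tau)}>\epsilon\}\subset\tilde D\subset\{\sd_{D(\tau)}>-\epsilon\}$. There is a constant $\gamma_0\in(0,1]$ such that $\tilde D$ is $\gamma_0$-regular, with \eqref{rreg} valid also for $l=m+1$.
\end{lemma}

\begin{proof}
If $\Gamma_h(\tau)$ is replaced by $\Sigma(\tau)$, the integral in \eqref{filter} becomes $\Theta_\kappa*\psi_\alpha$. Apply Lemma \ref{flux} to this integral and to its derivatives in $x'$. For small $h$,
\[
\|\tilde\psi_\alpha-\psi_\alpha\|_{C^{m+1}}\le C(h^p\kappa^{-M}+\kappa^N)\le Ch^{p-\delta/2}.
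\]
Define $F$ like $\tilde F$, with $\psi_\alpha$ in place of $\tilde\psi_\alpha$. Then $\|\tilde F-F\|_{C^{m+1}(U)}\le\epsilon$ for small $h$. Each function $\psi_\alpha(x')-x_{d+1}$ has the sign of $\sd_{D(\tau)}$ and at least its modulus. The same is therefore true of $F$, and $|\nabla F|\ge1$ on $\Sigma(\tau)$. The sets $D$ and $D(\tau)$ agree outside $\{|\sd_D|\le\ell_0/4\}$. This proves the inclusions, and shows that $|\nabla\tilde F|\ge1/2$ on $\{\tilde F=0\}$. The regularity follows from the implicit function theorem, because the signed distance to a $C^{m+1}$ hypersurface is $C^{m+1}$, with bounds.
\end{proof}

\subsection{Surgery}

The regularity radius has dropped from $1$ to $\gamma_0$. The surgery must restore it while satisfying \eqref{ball}. The point of the next lemma is that $c_*$ does not depend on $\gamma$.

\begin{lemma}\label{surg}
There is a constant $c_*\in(0,1]$, depending only on $d$ and $m$, such that for every $\gamma\in(0,1]$ there exists $R$ with the following property. If $D$ is $\gamma$-regular, with \eqref{rreg} valid also for $l=m+1$, then there is a $c_*$-regular set $D'$ such that $\pm\,\sd_D\ge R$ implies $\pm\,\sd_{D'}\ge R$.
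\end{lemma}

\begin{proof}
Write $s=\sd_D$ and let $R\ge12$. If $\{s\ge R\}$ is empty, take $D'=\emptyset$. Otherwise define the $1$-Lipschitz functions
\[
\alpha=R-\dist(\cdot,\{s\ge R\}),\qquad\beta=\dist(\cdot,\{s\le-R\})-R .
\]
They satisfy $\alpha\le s\le\beta$. We look for $D'=\{f>0\}$, with $f>0$ on $\{\alpha>0\}$ and $f<0$ on $\{\beta<0\}$. Let a bar denote convolution with a fixed even nonnegative mollifier supported in the unit ball, and put
\[
g=\beta-\alpha\ge0,\qquad f_0=(\bar\alpha+\bar\beta)/2 .
\]
All derivatives of $f_0$ of positive order are bounded independently of $D$ and $R$.

\medskip\noindent\emph{Flatness where the gap $g$ is small.} If $\alpha(x)\le R/2$, comparison with the distance to a nearest point of $\{s\ge R\}$ gives a unit vector $e$ such that
\begin{equation}\label{semi}
\alpha(y)\ge\alpha(x)+e\cdot(y-x)-|y-x|^2/R\qquad\mbox{for all }y .
\end{equation}
Likewise, if $\beta(x)\ge-R/2$, then $\beta(y)\le\beta(x)+e'\cdot(y-x)+|y-x|^2/R$ for a unit vector $e'$. When both hold, the choice $y=x+R(e-e')/4$ shows that $|e-e'|^2\le8g(x)/R$.

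Suppose that $|f_0(x)|\le3$ and $\bar g(x)\le1$. There is a point $x'\in B(x,1)$ with $g(x')\le\bar g(x)$, and $|\alpha(x')|,|\beta(x')|\le6$. The inequalities above, applied at $x'$, give an affine function $L$ with $|\nabla L|=1$ and
\begin{equation}\label{flat}
|\alpha-L|+|\beta-L|\le C(\bar g(x)+1/R)\qquad\mbox{on }B(x,3).
\end{equation}
The same bound then holds for $f_0-L$ and $\bar g$ in $C^m(B(x,2))$. In particular, there is a constant $c_1\in(0,1/3)$ such that, for $R\ge2/c_1$,
\begin{equation}\label{grad}
|f_0(x)|\le3\ \mbox{ and }\ \bar g(x)\le3c_1\qquad\Longrightarrow\qquad|\nabla f_0|>1/2\ \mbox{ on }B(x,2).
\end{equation}

\noindent\emph{Transversality where the gap is large.} Tile $\R^{d+1}$ by closed cubes $Q$ of diameter $1/2$. Let $\chi_Q$ be translates of a cutoff function which equals $1$ on $Q$ and is supported in the interior of the doubled cube. The cubes fall into $2^{d+1}$ classes, in each of which the supports are disjoint. Call $Q$ bad if $|f_0|+|\nabla f_0|\le1/2$ somewhere in $Q$.

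Consider a family of functions that is bounded in $C^{d+2}$ on the doubled cube. For each $\epsilon>0$ there is $\epsilon'>0$ such that every $\varphi$ in the family admits a constant $a$ with
\[
|a|\le\epsilon\qquad\mbox{and}\qquad|\varphi+a|+|\nabla\varphi|\ge\epsilon'\ \mbox{ on }Q.
\]
Otherwise a $C^{d+1}$ limit of such functions would have all of $[-\epsilon,\epsilon]$ as critical values, contrary to Sard's theorem.

We treat the classes one after another. For each bad cube $Q$ of class $l$, we apply this fact to the current function with $\epsilon=\epsilon_l$, and add $a\chi_Q$ to it. The numbers $\epsilon_l$ are chosen successively so small that all later additions together have $C^1$ norm at most $\epsilon_l'/2$, and that the sum $f_1$ of all additions has $C^1$ norm at most $c_1/2$. Then
\begin{equation}\label{trans}
|f_0+f_1|+|\nabla(f_0+f_1)|\ge c_2\ \mbox{ on }\R^{d+1},\qquad\|f_1\|_{C^m}\le C,
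\end{equation}
where $c_2>0$ and $C$ depend only on $d$ and $m$.

\medskip\noindent\emph{Definition of $D'$.} Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Define
\begin{equation}\label{surgery}
\chi=\chi_0(R\bar g)\,\chi_0(8|s|/\gamma),\qquad f=f_0+f_1+\chi\,(s-f_0),\qquad D'=\{f>0\}.
\end{equation}
Let $x\in{\rm supp}\,\chi$. Then $\bar g(x)\le3/R$, and $|f_0(x)|\le3$ because $\bar\alpha\le\bar s\le\bar\beta$. By \eqref{flat}, the derivatives of $\chi$ at $x$ up to order $m$ are bounded independently of $R$, and $f_0-L=O(1/R)$ in $C^m$ near $x$. On $B(x,\gamma/2)$, the function $s-L$ is $O(1/R)$, and it is bounded in $C^{m+1}$ in terms of $\gamma$. By interpolation,
\[
\|\chi\,(s-f_0)\|_{C^m(\R^{d+1})}\to0\qquad\mbox{as }R\to\infty,
\]
uniformly in $D$ for fixed $\gamma$. We take $R$ so large that this norm is less than $\min(c_1,c_2)/2$. By \eqref{trans}, $|\nabla f|\ge c_2/2$ on $\{f=0\}$, and the derivatives of $f$ of orders $1,\dots,m$ are bounded independently of $\gamma$. So the signed distance of $D'$ satisfies \eqref{rreg} with a radius $c_*$ independent of $\gamma$.

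\medskip\noindent\emph{The sign of $f$.} Let $\alpha(x)>0$. If $f_0(x)\ge c_1$, then $f(x)>0$. If $f_0(x)<c_1$, then $\alpha(x)\le\bar\alpha(x)+1<2$, and \eqref{semi} gives
\begin{equation}\label{gap}
f_0(x)=\bar\alpha(x)+\bar g(x)/2\ge\alpha(x)-1/R+\bar g(x)/2 .
\end{equation}
Thus \eqref{grad} applies, and $f_1(x)=0$. So $f(x)$ is a convex combination of $f_0(x)$ and $s(x)>0$, and it is positive if $f_0(x)>0$. If $f_0(x)\le0$, then \eqref{gap} gives $\bar g(x)\le2/R$ and $\alpha(x)\le1/R$. By \eqref{flat}, $0<s(x)\le\beta(x)\le C/R\le\gamma/4$ for large $R$. Hence $\chi(x)=1$ and $f(x)=s(x)>0$.

By symmetry, $f<0$ on $\{\beta<0\}$, and in particular $D'$ is bounded. The sets $\{\alpha>0\}$ and $\{\beta<0\}$ are the unions of the open balls of radius $R$ centered in $\{s\ge R\}$ and $\{s\le-R\}$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{THM2}}

We return to the original scale. Let $D_j$ be $r$-regular and let $h/r$ be small. By Section \ref{settings} and Lemma \ref{energy}, the flow $D_j(t)$ and the solution of \eqref{FEM} exist on $[t_j,t_{j+1}]$, and their surfaces are within distance $r$ of each other. Lemma \ref{recon} gives a $\gamma_0r$-regular set $\tilde D$ which agrees with $D_j(t_{j+1})$ at distances from $\Sigma_j(t_{j+1})$ greater than
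\[
\tfrac12\tau_0r(h/r)^{p-\delta}\le\nu(t_{j+1}-t_j).
\]
In Step 3 we dilate $\tilde D$ by the factor $c_*/r$, apply Lemma \ref{surg} with $\gamma=\gamma_0c_*$, and dilate back. The resulting set $D_{j+1}$ is $r$-regular. It satisfies \eqref{ball} with radius $\Lambda r$, where $c_*\Lambda$ is the radius given by Lemma \ref{surg}. The theorem follows by induction on $j$.\hfill$\square$

\subsection{Proof of Theorem \ref{THM3}}\label{final}

For small $h$, Theorem \ref{THM2} applies with $R=\Lambda h^\theta$ and $\nu\le h^{p-(p+1)\theta-\delta}$. If $\theta=p/(p+2)$, the last exponent equals $\theta-\delta$. Since $w$ is $1$-Lipschitz, part (a) follows from Theorem \ref{THM1}(a).

For part (b), choose $N\ge q/\theta$ in \eqref{regular}. This gives the first estimate in \eqref{main}. If $\Gamma(t_j)$ is empty, then so is $\Sigma_j$. Otherwise Theorem \ref{THM1}(b) shows that $e=\sd_{D_j}-\sd_{\Omega(t_j)}$ satisfies $|e|\le Ch^q$. The assumption on $q$ and $p\le2k$ imply that $\theta\le(k-\frac12)/(2k+1)$, and in particular $h^q=o(r)$.

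The surfaces $\Gamma(t)$, $t\in\I$, are uniformly smooth and $D_j$ is $r$-regular. So $|\nabla^me|\le Cr^{1-m}$ within distance $r/2$ of $\Gamma(t_j)$. Since $k+2\le m/3$, interpolation on balls of radius $r/4$ gives, within distance $r/4$ of $\Gamma(t_j)$,
\[
|\nabla^le|\le C(h^q/r)^{1-l/m}r^{1-l}\le Ch^{\frac23(q-\theta)-(k+1)\theta}\qquad\mbox{for }l\le k+2 .
\]
The last exponent is at least
\[
\frac{2k+1}{3}-\frac{(k+\frac53)(k-\frac12)}{2k+1}=\frac{2k^2+k+7}{6(2k+1)}>0 .
\]
Hence $e\to0$ in $C^{k+2}$ on this neighborhood. The function $\sd_{D_j}$ is then strictly monotone and changes sign along each normal segment of $\Gamma(t_j)$, so $\Sigma_j$ is a normal graph.

The flat simplices of the mesh lie in the same neighborhood. On them, the closest point projection $\id-\sd_{D_j}\nabla\sd_{D_j}$ has derivatives of orders $1,\dots,k+1$ bounded independently of $r$. Therefore $\|\id-I_h\id\|_{L^\infty(\Sigma_j)}\le Ch^{k+1}$. The same holds for $\Pi_h^0$ by its $L^\infty$ stability. Thus $\dH(\Gamma_h^j,\Sigma_j)\le Ch^{k+1}$, which proves the second estimate in \eqref{main}. Finally, if $p=2k$ and $\theta<(k-1)/(2k+1)$, then $q\ge k+1$ for small $\delta$.\hfill$\square$

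\section{Conclusion}

When the singularities of a mean curvature flow are spherical or cylindrical, surgeries affect its regular part by less than any power of the surgery scale. As a consequence, a parametric FEM on quasi-uniform meshes can be continued through all singularities, with the correct topology and with optimal-order errors at regular times. The finite element scheme enters only through Lemmas \ref{energy} and \ref{flux}, and the surgery only through the conclusion of Lemma \ref{surg}. Either can be replaced by another method with the same properties.

The analysis is semidiscrete: time integration, surface integrals and distance functions are taken to be exact. Some constants come from compactness arguments, and we have not tested the algorithm numerically. For linear elements and for variant (I), we do not know whether the arbitrarily small loss in the exponent can be removed.

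\end{document}
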